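\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,a4wide}
\title{Mahler's criterion for Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\def\Z{\mathbf Z}
\def\Q{\mathbf Q}
\def\R{\mathbf R}
\def\C{\mathbf C}
\def\cO{\mathcal O}
\def\cD{\mathcal D}
\def\db{\bar\partial}
\def\ddb{i\partial\bar\partial}
\def\reg{\mathrm{reg}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\BIG}{Big}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}
\maketitle

In this paper we prove a version of Mahler's compactness criterion for Calabi--Yau varieties of any dimension. The Morrison--Kawamata cone conjecture predicts that the divisors on such a variety have a reduction theory like that of positive definite quadratic forms. For abelian varieties this is literally true, and it is how the conjecture is proved \cite{PS}. Mahler's criterion is the basic compactness statement of that theory: flat tori of volume 1 can degenerate only by acquiring short loops.

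On a general Calabi--Yau variety there is no arithmetic group to work with, but every ample class contains a Ricci-flat metric. Let $\alpha$ be an ample class on $X$, scaled so that $\alpha^n=1$, and give $X$ this metric. For $0<\epsilon<1$, an {\it $\epsilon$-short loop} is a loop in a ball $B(x,r)$, with $r\le\epsilon$, which has infinite order in $H_1(B(x,r/\epsilon),\Z)$. We call $(X,\alpha)$ {\it $\epsilon$-thick} if it has no $\epsilon$-short loop and the Seshadri constant of $\alpha$ at a very general point is at least $\epsilon$. If $\alpha$ is only big and movable, we apply these notions to its ample model $X_\alpha$, which is usually singular.

The main result is as follows.

\begin{theorem}\label{main}
Let $X$ be a $\Q$-factorial terminal projective variety with $K_X\sim0$ and $H^2(X,\cO_X)=0$. Let $\mathcal A$ be a set of big movable classes of volume 1, lying on rational rays. The following are equivalent.
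\begin{enumerate}
\item $\mathcal A$ is covered by the $\Bir(X)$-translates of a compact subset of the big cone.
\item The Ricci-flat spaces $X_\alpha$, for $\alpha\in\mathcal A$, have bounded diameter.
\item There is an $\epsilon>0$ such that $X_\alpha$ is $\epsilon$-thick for all $\alpha\in\mathcal A$.
\end{enumerate}
\end{theorem}

It comes from a statement which is uniform in $X$.

\begin{theorem}\label{uniform}
Let $X$ be a projective $n$-fold with canonical singularities and $K_X\sim0$. Let $\alpha$ be an ample class on a rational ray, with $\alpha^n=1$.
\begin{enumerate}
\item If $(X,\alpha)$ is $\epsilon$-thick, then its diameter is at most $C(n,\epsilon)$.
\item If the diameter is at most $d$ and $H^2(X,\cO_X)=0$, then there are a Cartier divisor $M$ and a positive integer $m\le C(n,d)$ such that $2m\alpha-M$ and $2M-m\alpha$ are pseudo-effective.
\end{enumerate}
In particular, the $n$-folds of this kind with $H^2(\cO)=0$ which have an $\epsilon$-thick polarisation are birationally bounded.
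\end{theorem}

We do not prove the cone conjecture. Theorem \ref{main} settles it on the thick part of the cone, and Corollary \ref{criterion} says what remains.

The conjecture is known in dimension 2, for abelian varieties and for hyperk\"ahler manifolds. Given good minimal models, it is also known for rationally connected klt Calabi--Yau pairs; see F.~Xu \cite{Xu} for this result and further references. On the metric side, Donaldson--Sun \cite{DS} proved that non-collapsed K\"ahler--Einstein manifolds in {\it integral} classes are bounded. Their method needs a line bundle, whereas our task is to produce one. Without a polarisation, Liu--Sz\'ekelyhidi \cite{LS} treated tangent cones, and the preprint \cite{NC} treats limits and deformation finiteness for non-collapsed K\"ahler manifolds. That preprint is the closest work to part 2 of Theorem \ref{uniform}, and we claim no novelty for the smooth case of that part. Two things are new here. Singular varieties are allowed, as they must be for the movable cone in dimension at least 4. Secondly, non-collapsing is a conclusion: we show that a collapsing sequence must develop either short loops or a local holomorphic fibration with small fibres.

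\section{The cone conjecture}

We work over $\C$. A {\it Calabi--Yau variety} is a projective variety of dimension $n\ge2$ with canonical singularities and $K_X\sim0$. A {\it polarisation} is a positive real multiple of an ample divisor class. For classes in $N^1(X)$ we write $\beta\le\gamma$ if $\gamma-\beta$ is pseudo-effective. The big cone is $\BIG(X)$, and $\BIG(X)_+$ is the convex hull of the rational points of its closure.

For the rest of this section $X$ is also terminal and $\Q$-factorial, so that $\Bir(X)$ acts on $N^1(X)$. By \cite{BCHM}, a big movable class $\alpha$ on a rational ray is the pullback of a polarisation, also written $\alpha$, under a birational contraction $X\dashrightarrow X_\alpha$. The variety $X_\alpha$ is Calabi--Yau and has the same $H^2(\cO)$ as $X$. We use the following form of the conjecture.

\begin{conjecture}\label{conj}
There is a rational polyhedral fundamental domain for $\Bir(X)$ acting on $\BIG(X)_+$.
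\end{conjecture}

Suppose good minimal models exist and rational pseudo-effective classes on $X$ are effective. Then this is equivalent to Kawamata's conjecture for the movable cone, and it implies Morrison's conjecture for the nef cone of every minimal model \cite{GLSW}.

\begin{corollary}\label{criterion}
Suppose $H^2(X,\cO_X)=0$. Then Conjecture \ref{conj} holds if and only if there is a number $d$ with the following property. If $\alpha$ is a big movable class of volume 1 on a rational ray and $X_\alpha$ has diameter greater than $d$, then $\alpha\ge D\ge0$ for some integral divisor class $D\ne0$.
\end{corollary}

{\bf Examples.} Suppose $X$ is fibred over $\mathbf P^1$, with fibre $D$, and let $H$ be ample. The classes $H+tD$, scaled to volume 1, have Seshadri constants tending to 0 as $t\to\infty$, and they eventually dominate $D$. This is the kind of degeneration that the conjecture allows. For a second example take a maximal degeneration of quintic threefolds. The Seshadri constants are bounded below while the diameters tend to infinity \cite{LT}. So the condition on loops cannot be removed from Theorem \ref{uniform}.

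We need the following results. The first is in Birkar \cite[Corollaries 1.4 and 1.6]{Bi}, the second in Serebrennikov \cite{Se}, and the third in Looijenga \cite[Section 4]{Lo}.

\begin{theorem}\label{inputs}
\begin{enumerate}
\item There is a $k=k(n)$ such that $|kM|$ is birational for every big $\Q$-Cartier integral divisor $M$ on a Calabi--Yau $n$-fold. Calabi--Yau $n$-folds with an ample integral divisor of bounded volume form a bounded family.
\item The Calabi--Yau varieties birational to $X$, equipped with the class of an ample integral divisor of bounded volume, fall into finitely many isomorphism classes.
\item Let a group preserve a lattice $\Lambda$ and an open non-degenerate convex cone $C$. If it has finitely many orbits on the extreme points of the convex hull of $C\cap\Lambda$, then it has a rational polyhedral fundamental domain on $C_+$.
\end{enumerate}
\end{theorem}

Applied to ample models, part 2 shows that big movable integral divisors of bounded volume on $X$ form finitely many $\Bir(X)$-orbits in $N^1(X)$.

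\begin{lemma}\label{dominate}
Let $\alpha$ be big, movable and on a rational ray, and suppose $\alpha\ge H$ with $H$ ample. Then $H^{n-1}\cdot\alpha\le\vol(\alpha)$, and at very general points the Seshadri constant of $(X_\alpha,\alpha)$ is at least that of $H$.
\end{lemma}
{\bf Proof:} Take a common resolution, with maps $p$ to $X$ and $q$ to $X_\alpha$. The positive part of $p^*\alpha$ is $q^*\alpha$, so $q^*\alpha\ge p^*H$. Both classes are nef and $p_*q^*\alpha=\alpha$, which gives the first claim. A pseudo-effective class is nonnegative on curves through a very general point, which gives the second. QED

\section{Ricci-flat metrics and their limits}

A polarisation on a Calabi--Yau variety contains a unique closed positive current $\omega$ with bounded local potentials which is a Ricci-flat K\"ahler metric on $X_\reg$ \cite{EGZ}. We start from the following theorem of Guo--Song--Sturm \cite{GSS} and Sz\'ekelyhidi \cite{Sz}.

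\begin{theorem}\label{rcd}
The completion of $(X_\reg,\omega)$ is homeomorphic to $X$ and is a non-collapsed $RCD(0,2n)$ space. The singular set of $X$ has capacity zero. There is an $\epsilon(X)>0$ such that the volume density is at most $1-\epsilon(X)$ at every singular point.
\end{theorem}

We use the standard theory of such spaces freely: Bishop--Gromov comparison, the splitting theorem, volume convergence and the fact that tangent cones are metric cones \cite{DG}, the Sobolev and Poincar\'e inequalities, and the gradient estimate.

A {\it limit space} is a pointed Gromov--Hausdorff limit $Z$ of polarised Calabi--Yau $n$-folds $(X_i,x_i)$, with any scaling, such that $\vol B(x_i,1)$ is bounded below. Tangent cones of limit spaces are limit spaces. Let $Z_\reg$ be the set of points with Euclidean tangent cone, and let $S$ be its complement.

\begin{proposition}\label{limits}
The set $Z_\reg$ is open. After passing to a subsequence, the metrics, complex structures and unit holomorphic volume forms converge smoothly on its compact subsets. On a bounded set, the $r$-neighbourhood of $S$ has volume $O(r^{4-\eta})$ for every $\eta>0$.
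\end{proposition}
{\bf Proof:} Suppose first that the numbers $\epsilon(X_i)$ are bounded below. Then the middle part of a ball of almost Euclidean volume in $X_i$ is smooth, and Anderson's theorem \cite{An1} gives the first two claims.

Next we check that a limit cone which splits off $\R^{2n-3}$ is Euclidean. The $X_i$ have no boundary, since their singular sets have capacity zero. So half-spaces do not occur \cite{BNS}. For the product of $\R^{2n-2}$ with a cone of angle $\theta$, the holonomy has complex determinant $e^{\pm i\theta}$. It preserves the volume form, so $\theta=2\pi$. Hence in a limit cone $\R^{2n-3}\times C(Y)$ the surface $Y$ is smooth, orientable and of curvature 1, so it is the round sphere. By compactness $S$ lies in a quantitative stratum of dimension $2n-4$, and the volume estimate is \cite{ABS}.

Now apply this to the blow-ups of a single $X$. Iterated tangent cones at a singular point lead to $\R^k\times C(Y)$, with $Y$ a smooth Einstein manifold other than the round sphere. The density does not decrease on the way, and it ends below $1-\epsilon(n)$ by Anderson's gap theorem \cite{An1}. So we may take $\epsilon(X)=\epsilon(n)$. QED

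There are therefore cutoff functions $\eta_r$ which vanish near $S$, equal 1 outside its $r$-neighbourhood, and satisfy $|\nabla\eta_r|^2+|\Delta\eta_r|\le Cr^{-2}$. Locally $\nabla\eta_r\to0$ in $L^3$. The same holds for suitable cutoffs if we add to $S$ an analytic subset of $Z_\reg$ of codimension 2. This has the usual consequences, for $S$ or for the enlarged set.
\begin{itemize}
\item Removing it does not disconnect an open set.
\item A function with bounded gradient on its complement extends to a locally Lipschitz function. So does a bounded function with constant Laplacian.
\item A function $w\ge0$ on its complement with $\Delta w\ge-C$ and $w\in L^6$ is locally bounded and locally in $W^{1,2}$, by the Caccioppoli inequality and Moser iteration.
\end{itemize}
A {\it holomorphic function} on $Z$ means a continuous function which is holomorphic on $Z_\reg$.

Let $\cD=\db+\db^*$ act on $(0,*)$-forms on $Z_\reg$. Ricci-flatness gives $2\cD^2=\nabla^*\nabla$. Let $W$ be the $W^{1,2}$-completion of the smooth forms with compact support in $Z_\reg$. The next lemma applies in particular to $Z=X$.

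\begin{lemma}\label{dirac}
\begin{enumerate}
\item If $v$ and $\cD v$ are in $L^2(Z_\reg)$, then $v\in W$.
\item If $v$ is an $L^2$ form, or a tuple of them, with $|\cD v|\le a|v|+b$ on a ball, then $\sup|v|\le C(\|v\|_{L^2}+b)$ on a smaller ball. Here $C$ depends only on $n$, $a$, the radii and a lower volume bound.
\end{enumerate}
\end{lemma}
{\bf Proof:} Part 1 says that $\cD$ is self-adjoint on $W$. So we must show that an $L^2$ solution of $\cD v=\pm iv$ is zero. With $\kappa=1/4n$, the refined Kato inequality reads
\[(1+\kappa)|\nabla|v||^2\le|\nabla v|^2+C|\cD v|^2.\]
Hence $w=|v|^{1-\kappa}$ satisfies $\Delta w\ge-Cw$ on $Z_\reg$. Since $w\in L^p$ for some $p>2$, Proposition \ref{limits} gives $w(|\nabla\eta_r|+|\Delta\eta_r|)\to0$ locally in $L^1$. So the inequality can be tested against the heat kernel of $Z$, and $w$ is locally bounded. Cutting off now shows that $v\in W$. As $\cD$ is symmetric on $W$, we get $v=0$.

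For part 2, $v$ is locally in $W$ by part 1. In the identity $\langle\nabla v,\nabla v'\rangle=2\langle\cD v,\cD v'\rangle$ take $v'=\chi^2\min(|v|,M)^{p-2}v$, with $\chi$ a cutoff, and apply Moser iteration. QED

\section{Holomorphic functions and the Koszul complex}\label{sect-koszul}

Let $Z=\lim X_i$ be a limit space and $f=(f_1,\ldots,f_N)$ a holomorphic map on $Z$. On any ball, $f$ is a uniform limit of harmonic maps $f^i$ on $X_i$ \cite{AH}, and these are uniformly Lipschitz. Smooth convergence gives $\db f^i\to0$ in $L^2$. Since $\cD\db f^i=0$, Lemma \ref{dirac} gives $\db f^i\to0$ uniformly.

We want to make $f^i$ exactly holomorphic. H\"ormander's method is not available, because we know no pseudoconvex domain in $X_i$ of the right size. Instead we deform the Koszul complex of $f^i$, by an iteration in the manner of Kuranishi theory.

Let $A$ be the graded-commutative algebra generated by the $(0,*)$-forms and by symbols $\xi_1,\ldots,\xi_N$ of degree $-1$. Write $\partial_j=\partial/\partial\xi_j$ and
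\[Q=\db+\sum_j f_j\partial_j.\]
This is a derivation of degree 1, and $Q^2=\sum_j(\db f_j)\partial_j$. On terms containing $p$ of the symbols we multiply the natural metric by a weight $e^{-\rho_p}$, where $\rho_p$ is locally Lipschitz on $Z$ and smooth on $Z_\reg$.

\begin{proposition}\label{koszul}
Suppose $f^{-1}(0)$ is compact and nonempty. Suppose that for some choice of weights
\begin{equation}\label{gap}
\|v\|^2\le C_0\left(\|Qv\|^2+\|Q^*v\|^2\right)
\end{equation}
for all smooth $v$ of degree 1 with compact support in $Z_\reg$. Then on a neighbourhood of $f^{-1}(0)$, the map $f$ is a uniform limit of holomorphic maps defined on the corresponding open subsets of $X_i$.
\end{proposition}
{\bf Proof:} Write $B(r)$ for balls about the base points. Choose $a$ with $f^{-1}(0)\subset B(a)$, and let $\ell$ be large. On $B(3\ell)\subset X_i$ define $Q$ using $f^i$. Approximate the weights by functions with uniform local Lipschitz bounds, converging in $C^1$ on compact subsets of $Z_\reg$. Then $Q+Q^*$ differs from $\cD$ by a bounded operator of order zero, and $Q^2=o(1)$ pointwise. Here $o(1)$ refers to $i\to\infty$ with $\ell$ fixed. The constants $C$ below depend on neither $i$ nor $\ell$, once $i$ is large.

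{\it Step 1.} For large $i$, inequality (\ref{gap}) holds with constant $2C_0$ for all $v\in W$ of degree 1 supported in $\overline{B(2\ell)}\subset X_i$. Indeed, a sequence of counterexamples of norm 1 is bounded in $W^{1,2}$. By the Sobolev inequality its $L^2$ norm cannot concentrate near $S$. So it has a limit of norm 1 on $Z_\reg$, which lies in $W$ by Lemma \ref{dirac} and violates (\ref{gap}).

{\it Step 2.} Let $v$ have degree 1 and support in $B(2a)$, with $v$ and $Qv$ bounded. By Step 1 we can solve the Dirichlet problem $(QQ^*+Q^*Q)w=v$ on $B(2\ell)$. Put $u=Q^*w$ and $y=Qw$. The $L^2$ norms of $w,u,y$ are at most $C\|v\|$, and
\[(Q+Q^*)w=u+y,\qquad (Q+Q^*)(u+y)=v+(Q^2+Q^{*2})w.\]
By Lemma \ref{dirac}, the forms $u$ and $y$ are locally in $W$ on $B(2\ell)$, and they are bounded by $C\sup|v|$ on $B(4a)$.

Let $\chi$ be a cutoff supported in $B(2\ell)$ and equal to 1 on $B(\ell)$. For degree reasons, the inner product of $(Q+Q^*)(\chi u)$ with $(Q+Q^*)(\chi y)$ is $\langle Q^2(\chi u),\chi y\rangle$, which is small. Hence the error
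\[e=v-Qu=Q^*y\]
has $L^2$ norm at most $C\|v\|$ on $B(\ell)$. It satisfies $Qe=Qv-Q^2u$ and $Q^*e=Q^{*2}y$. Apply Step 1 to $\chi'e$, where $\chi'$ is supported in $B(\ell)$, equals 1 on $B(4a)$ and has slope at most $2/\ell$. Then apply Lemma \ref{dirac} again. The result is
\[\sup_{B(3a)}|v-Qu|\le C\sup|Qv|+(C/\ell+o(1))\sup|v|.\]

{\it Step 3.} We remove the condition on the support. From now on all elements of $A$ are defined on $U=B(3a)\cap(X_i)_\reg$, are bounded and have bounded $\db$. They form an algebra, on which $|\cdot|$ will denote the supremum norm.

Outside $B(a)$ put $k=\sum_j\overline{f^i_j}\,\xi_j/\sum_j f^i_j\overline{f^i_j}$. The element $Qk=1+\db k$ is invertible, because $\db k$ is nilpotent. Thus $k'=k(Qk)^{-1}$ satisfies $Qk'=1+o(1)$. Let $\zeta$ be a cutoff supported in $B(2a)$ and equal to 1 near $\overline{B(a)}$. Put
\[\kappa=(1-\zeta)k',\qquad \tau=\zeta+(\db\zeta)k'.\]
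Then $Q\kappa=1-\tau+o(1)$ and $Q\tau=o(1)$. For $v$ of degree 1 on $U$, let $u$ be given by Step 2 applied to $\tau v$, and set $hv=u+\kappa v$. If we fix $\ell$ large and then take $i$ large, the linear operator $h$ satisfies
\begin{equation}\label{homotopy}
|hv|\le C|v|,\qquad |v-Qhv|\le\tfrac14|v|+C|Qv|.
\end{equation}

{\it Step 4.} For an $N$-tuple $g=f^i+t$ of elements of degree 0, put
\[Q_g=\db+\sum_l g_l\partial_l,\qquad e_j(g)=Q_gg_j.\]
Then $Q_g^2=\sum_l e_l\partial_l$. Applying this to $g_j$ gives the Bianchi identity
\[Qe_j=\sum_l\left(e_l\,\partial_lt_j-t_l\,\partial_le_j\right),\]
so $|Qe|\le C|t||e|$. Also
\[e(g-he)=e-Qhe+O\big((|t|+|e|)|e|\big).\]
By (\ref{homotopy}) there is a $c>0$, independent of $i$, such that replacing $g$ by $g-he$ at least halves $|e|$ whenever $|t|+|e|\le c$.

Start this iteration at $g=f^i-z$, where $z\in\C^N$ has norm less than $c/2$. The initial error is $\db f^i=o(1)$. So the iteration converges uniformly, and holomorphically in $z$, to a solution $g(z)=f^i-z+o(1)$ of $e(g)=0$. Let $G(x,z)\in\C^N$ be the part of $g(z)$ containing no symbol $\xi_j$. The equation implies
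\[\db_xG_j=\sum_l a_{jl}G_l\]
for certain bounded $(0,1)$-forms $a_{jl}$. In particular $G$ is holomorphic in $z$ with values in $W^{1,p}_{\rm loc}(U)$, for every finite $p$.

Where $f^i(x)$ has norm less than $c/8$, the contraction principle shows that $G(x,z)=0$ has a unique small solution $z=F^i(x)=f^i(x)+o(1)$. The map $F^i$ is locally in $W^{1,p}$. Since $\db_xG$ vanishes where $G$ does, implicit differentiation gives $\db F^i=0$. By normality $F^i$ extends over the singular points of $X_i$. QED

Our first application is to cones.

\begin{proposition}\label{cones}
Let the limit space $Z$ be a metric cone. Then there is a holomorphic map $f:Z\to\C^N$ with homogeneous components which vanishes exactly at the vertex, has rank $n$ somewhere, and satisfies (\ref{gap}).
\end{proposition}
{\bf Proof:} Let $\rho$ be half the squared distance from the vertex $o$, so that $\ddb\rho=\omega$. With weight $e^{-k\rho}$, the Bochner--Kodaira formula gives
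\begin{equation}\label{bk}
\|\db v\|^2+\|\db^*v\|^2\ge k\|v\|^2
\end{equation}
for compactly supported $(0,q)$-forms with $q\ge1$. By Lemma \ref{dirac} such forms are dense in the graph norm. So H\"ormander's estimate holds on $Z$.

We can therefore use the peak section construction of \cite[Section 3.2]{DS} for the trivial bundle with metric $e^{-k\rho}$; compare \cite{LS}. Besides H\"ormander's estimate it requires only the Sobolev inequality and Proposition \ref{limits}. We recall the steps. Given $y\ne o$, cut off the Gaussian section on a tangent cone at $y$, so that it has compact support in the regular part. Transplant it to $(Z,k\omega)$ for suitable large $k$. The two connections differ by an almost closed 1-form. Dirichlet's theorem makes its periods almost integral, after $k$ is multiplied by a bounded integer. Now correct the section by H\"ormander's estimate. The supremum and gradient estimates for holomorphic sections show that the result has norm at least $1/2$ at $y$ and small norm at $o$. At a regular point, multiplying the Gaussian by linear functions gives local coordinates in the same way.

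So holomorphic functions separate $y$ from $o$, and give coordinates at a regular point. The terms in the expansion of a holomorphic function in homogeneous harmonic functions are holomorphic, because dilations are holomorphic. As the link is compact, finitely many terms of positive degree give a map $f$ with the required zero set and rank.

Finally take $\rho_p=k\rho-pd\log(1+\rho)$, with $d$ larger than the degrees of the $f_j$. Then $\sum f_j\partial_j$ is bounded independently of $k$, and $\ddb\rho_p\ge(k-C)\omega$. Every term of total degree 1 has form degree at least 1. So the Bochner--Kodaira formula gives (\ref{gap}) for large $k$. QED

\begin{corollary}\label{charts}
Let $Z=\lim X_i$, let $y_i\to y\in Z$, and let $s>0$. There is a $C$ such that for all large $i$ there are $r\in[1/C,s]$, $N\le C$ and a holomorphic map $F^i:B(y_i,r)\to\C^N$ with
\[F^i(y_i)=0,\quad |F^i|\le C,\quad |F^i|\ge2\text{ outside }B(y_i,r/2),\quad \int_{B(y_i,r/2)}(\ddb|F^i|^2)^n\ge1/C.\]
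\end{corollary}
{\bf Proof:} Suppose not. Choose $\lambda_j\to0$ such that $(Z,y)$, with distances divided by $\lambda_j$, converges to a cone. Choose $i(j)$ for which the conclusion fails with $C=j/\lambda_j$, and so large that the rescaled $X_{i(j)}$ converge to the same cone. Propositions \ref{koszul} and \ref{cones} give holomorphic maps converging to $f$ on a fixed ball about the vertex. Subtract their values at the centres and multiply by a large constant. The resulting maps satisfy the conclusion for large $j$, a contradiction. QED

\section{Local potentials on a limit space}

\begin{proposition}\label{potentials}
Let $x$ be a point of a limit space $Z$.
\begin{enumerate}
\item There are arbitrarily small connected neighbourhoods $V$ of $x$ with $H^1(V_\reg,\R)=0$.
\item Near $x$ we have $\omega=\ddb\varphi$ on $Z_\reg$, with $\varphi$ Lipschitz.
\end{enumerate}
\end{proposition}

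We use the extension theorems of Shiffman \cite{Sh} and Harvey \cite{Ha}. An analytic set of pure dimension $p$ extends across a closed set of $(2p-1)$-dimensional measure zero. On an $n$-dimensional manifold, holomorphic functions and closed positive $(1,1)$-currents extend across a closed set of $(2n-3)$-dimensional measure zero. We call sets of the latter kind {\it negligible}.

{\bf Proof:} {\it Step 1: a normal model.} A limit of the maps in Corollary \ref{charts} is a Lipschitz holomorphic map $F$ near $x$, proper over a ball and generically of rank $n$. The set $F(S)$ is negligible. By the theorems of Remmert and Shiffman the image of $F$ is analytic of dimension $n$. Composing with a linear projection, we get a proper, generically finite map $F:V\to B$ to a ball in $\C^n$, where $V$ is a connected neighbourhood of $x$.

Put $\Sigma=F(S\cap V)$. The Stein factorisation of $F$ over $B\setminus\Sigma$ is a connected normal finite cover. Its branch divisor extends across $\Sigma$. Removing $\Sigma$ does not change the fundamental group of the complement of that divisor. By the Grauert--Remmert theorem the cover extends to a normal finite cover $\overline V\to B$. After shrinking, $\overline V$ is Stein and contractible. The map to $\overline V$ extends holomorphically to $V_\reg$, because $F^{-1}(\Sigma)$ is negligible outside the critical locus of $F$. It identifies a dense open set $V^\circ\subset V_\reg$ with the complement of a negligible set in $\overline V_\reg$.

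The holomorphic volume form $\Omega$ and its inverse therefore extend to $\overline V_\reg$. Since $\Omega$ is square integrable, $\overline V$ has canonical singularities, and these are rational. On a resolution $\widetilde V$ we thus have $H^1(\cO)=H^2(\cO)=0$ and $H^1(\widetilde V,\R)=0$. The exceptional divisors are independent in $H^2(\widetilde V,\R)$, by the negativity lemma. Hence $H^1(V^\circ,\R)=H^1(\overline V_\reg,\R)=0$. The complement of $V^\circ$ does not locally disconnect $V_\reg$, so primitives of closed 1-forms extend from $V^\circ$ to $V_\reg$. This proves part 1.

{\it Step 2: a model adapted to $\omega$.} The form $\omega$ extends to a closed positive current $T$ on $\overline V_\reg$. It is dominated by the pullback of its pushforward to $B$, so it has locally finite mass on $\widetilde V$. Its trivial extension to $\widetilde V$ is closed and has no mass on divisors. By the vanishing above, after shrinking we can write $T=[D]+\ddb\psi$ with $D$ an $\R$-divisor.

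We use the minimal model program over a complex analytic germ \cite{Fu}. It gives a projective crepant $\Q$-factorial terminal model of $\overline V$, and a $D$-MMP from it which ends with a model $Y$ on which $D$ is semi-ample over $\overline V$. On $Y$ we then have
\[T=\theta+\ddb u,\]
where $u$ is quasi-plurisubharmonic and $\theta$ is the pullback of a K\"ahler form under a map $\Phi$ to a product of projective spaces. No divisor $E$ was contracted by the MMP. Otherwise the pullback of the positive current $\theta+\ddb u$ would equal $T-a[E]$, with $a>0$, near a general point of $E$. So $Y$ is terminal.

The form $\Omega$ vanishes on every exceptional divisor over $Y$, and nowhere on $V_\reg$. So the bimeromorphic map $V_\reg\dashrightarrow Y$ contracts no divisor. It is a local isomorphism on the complement $V'$ of an analytic set of codimension at least 2, and $\omega=\theta+\ddb u$ on $V'$.

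{\it Step 3: a Schwarz lemma.} The use of the Schwarz lemma here is modelled on \cite{So}. We work over a smaller ball in $B$ and write $\Delta=\tr_\omega\ddb$, so that
\[\Delta u=n-\tr_\omega\theta\le n.\]
The function $u$ is bounded above. It lies in every $L^p$ with $p$ finite, since $\Omega$ is holomorphic on a resolution of $Y$. By the remarks after Proposition \ref{limits}, applied to $C-u$, it is locally bounded and locally in $W^{1,2}$. Integrating the equation against cutoffs then gives $\tr_\omega\theta\in L^1_{\rm loc}(V)$.

The Chern--Lu inequality $\Delta\log\tr_\omega\theta\ge-C\tr_\omega\theta$ gives
\[\Delta(\log\tr_\omega\theta-Cu)\ge-Cn.\]
The positive part of $\log\tr_\omega\theta-Cu$ is in $L^6$, so it is locally bounded. Thus $\Phi$ has locally bounded derivative, and it extends continuously over $x$. It maps a neighbourhood of $x$ into an affine chart, so there $\theta$ has a bounded potential. Adding $u$ gives a bounded potential $\varphi$ for $\omega$. It is Lipschitz because $\Delta\varphi=n$. QED

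\section{Collapsing}

In this section we prove part 1 of Theorem \ref{uniform}. We first find a scale at which a collapsing sequence looks like a product. The argument is the usual point-picking and dimension reduction; compare \cite{KW}.

\begin{lemma}\label{product}
Let $(X_i,\alpha_i)$ have $\alpha_i^n=1$ and diameter tending to infinity. After passing to a subsequence, there are base points and numbers $r_i\to0$ such that $X_i$, with distances divided by $r_i$, converges to a limit space $\R^k\times K$. Here $k\ge1$, and $K$ is compact and not a point.
\end{lemma}
{\bf Proof:} Let $\vartheta(y,r)$ be the ratio of $\vol B(y,r)$ to the Euclidean value, and put $r(y)=\inf\{r:\vartheta(y,r)\le1/2\}$. Let $\mathcal L$ be the class of non-compact pointed limits $(Z,o)$, at scales $r_i\to0$, with $\vartheta(o,1)\ge1/2$ and $\vartheta(y,2)\le1/2$ for all $y$.

By Bishop--Gromov, volumes of balls grow at least linearly up to the scale of the diameter. So the volumes of unit balls in $X_i$ tend uniformly to 0, and so does $r(y)$. Rescaling at points where $r(y)$ is nearly maximal shows that $\mathcal L$ is nonempty.

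Choose $Z=\R^k\times K$ in $\mathcal L$ with $k$ maximal, and suppose $K$ is non-compact. Midpoints between two unit balls form a set of positive measure. So there is a regular point $y_0$ which is the midpoint of a geodesic of arbitrarily large length, whose projection to $\R^k$ has length at most 2. Fix $a>0$. As long as possible, choose $y_{j+1}\in B(y_j,a\,r(y_j))$ with $r(y_{j+1})>2r(y_j)$. The process stops, because $r(y_0)>0$ and $r\le2$. The last point $y$ satisfies $d(y,y_0)\le a\,r(y)$, and $r\le2r(y)$ on $B(y,a\,r(y))$.

Rescale by $r(y)$ and let the length of the geodesic tend to infinity. By the splitting theorem the limit splits off $\R^{k+1}$. Letting $a\to\infty$ gives a member of $\mathcal L$ which splits off $\R^{k+1}$, a contradiction. So $K$ is compact. Finally $Z$ is neither compact nor Euclidean. QED

{\bf Proof of Theorem \ref{uniform}, part 1:} Suppose the $(X_i,\alpha_i)$ are $\epsilon$-thick and their diameters tend to infinity. Let $Z=\R^k\times K$ be as in the lemma.

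Suppose first that $K_\reg$ has a nonzero parallel 1-form. By Proposition \ref{potentials} it has Lipschitz primitives locally on $Z$. It has no global primitive on $K$, since that would be a nonconstant harmonic function on a compact space. So it has nonzero period on some loop in $K$. Cover a large ball of $Z$ by finitely many small balls with primitives. The differences of the primitives form a real 1-cocycle on the nerve. For large $i$ we can transplant the loop, and a shrinking of the cover, to $X_i$. The cocycle has the same nonzero value on the new loop. As the large ball was arbitrary and $r_i\to0$, this gives $\epsilon$-short loops in $X_i$, a contradiction.

So $K_\reg$ has no parallel 1-form. The complex structure then preserves $\R^k$, and $Z=\C^m\times K$ is a K\"ahler product with $0<m<n$. Let $f$ be the projection to $\C^m$. We check (\ref{gap}) with trivial weights. The operator $(Q+Q^*)^2$ is the sum of the corresponding operator on $\C^m$ and $\frac12\nabla^*\nabla$ on $K$. The first is a harmonic oscillator. Its spectrum is discrete and its kernel lies in degree 0. This gives (\ref{gap}) on all components whose degree on $\C^m$ is nonzero. The remaining component of total degree 1 has type $(0,1)$ on $K$. On such forms $\nabla^*\nabla$ has a positive lower bound, by Rellich compactness and the absence of parallel forms.

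Proposition \ref{koszul} now gives holomorphic maps $F^i\to f$ near $\{0\}\times K$. For a fixed small ball $B\subset\C^m$, they restrict to proper surjective maps $V_i\to B$, with $V_i\subset X_i$ open. In the rescaled metrics the $F^i$ are uniformly Lipschitz and the $V_i$ have bounded volume. By the coarea formula, a subset of $V_i$ of positive measure is covered by fibres of dimension $n-m$ and bounded volume. So through a very general point of $X_i$ there is a subvariety $Y_i$ of dimension $n-m$ with
\[\alpha_i^{n-m}\cdot Y_i\le Cr_i^{2(n-m)}.\]
The Seshadri constant of $\alpha_i$ at that point is therefore $O(r_i^2)$. This is again a contradiction. QED

\section{The N\'eron--Severi space}

We now turn local potentials into line bundles, and deduce the main theorem.

{\bf Proof of Theorem \ref{uniform}, part 2:} Let $(X_i,\alpha_i)$ be any sequence satisfying the hypotheses. It is enough to find one $m$ which works along a subsequence. We may assume that $X_i$ converges to a compact limit space $Z$.

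By Proposition \ref{potentials} there are a finite open cover $\{U_a\}$ of $Z$ and bounded 1-forms $\lambda_a$ with $d\lambda_a=\omega$. After refining the cover, we have $\lambda_b-\lambda_a=dg_{ab}$ with $g_{ab}=-g_{ba}$ Lipschitz, and the functions $c_{abe}=g_{ab}+g_{be}+g_{ea}$ are constant. They form a real 2-cocycle $c$ on the nerve.

Apply Corollary \ref{charts} at finitely many points, with radii so small that each ball is relatively compact in some $U_a$. By the gradient estimate, we can choose the points so that the sets $\{|F^i|<1/2\}$ cover $X_i$ for large $i$. Bump functions of the $|F^i|^2$ then give smooth partitions of unity $\{\chi_a^i\}$ on $X_i$, whose supports meet only when the corresponding $U_a$ do. They are uniformly Lipschitz. Along a subsequence they converge, smoothly on $Z_\reg$, to a partition of unity $\{\chi_a\}$.

For any real 2-cocycle $c'$ on the nerve, the form
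\[\beta_i(c')=-\sum_{a,b,e}c'_{abe}\,\chi_a^i\,d\chi_b^i\wedge d\chi_e^i\]
is closed. Up to sign it represents the \v Cech class of $c'$ in $H^2(X_i,\R)$. As $H^2(X_i,\cO)=0$, it defines a class $b_i(c')\in N^1(X_i)$, which is the class of a Cartier divisor when $c'$ is integral. On the supports of the bump functions, the gradient estimate gives $\ddb|F^i|^2\le C\omega_i$. This is an inequality of currents with bounded potentials, so it restricts to every curve $\Gamma$, including curves in the singular locus. Hence
\begin{equation}\label{comass}
|b_i(c')\cdot\Gamma|\le C\,\|c'\|\;\alpha_i\cdot\Gamma,
\end{equation}
with $C$ independent of $i$.

Let $\beta$ be the limit of $\beta_i(c)$ on $Z_\reg$. A direct calculation gives $\beta=\omega-d\lambda$, where
\[\lambda=\sum_a\chi_a\lambda_a+\sum_{a,b}g_{ab}\,\chi_a\,d\chi_b.\]
Both $\lambda$ and $d\lambda$ are bounded. So Stokes' theorem, with the cutoffs $\eta_r$, gives $\int\beta^k\wedge\omega^{n-k}=\int\omega^n=1$. By bounded convergence, $b_i(c)^k\cdot\alpha_i^{n-k}\to1$ for every $k$.

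By (\ref{comass}), the class $\gamma_i=\alpha_i+t(b_i(c)-\alpha_i)$ is nef for some fixed $t>0$. All mixed intersection numbers of $\alpha_i$ and $\gamma_i$ tend to 1. Diskant's inequality \cite[Theorem F]{BFJ} says that for nef and big classes $\alpha,\gamma$, the largest $s$ with $\alpha\ge s\gamma$ satisfies
\[\Big((\alpha^{n-1}\gamma)^{\frac1{n-1}}-s(\gamma^n)^{\frac1{n-1}}\Big)^n\le(\alpha^{n-1}\gamma)^{\frac n{n-1}}-\alpha^n(\gamma^n)^{\frac1{n-1}}.\]
Applying it in both directions gives $\pm(b_i(c)-\alpha_i)\le o(1)\alpha_i$.

The nerve is finite, so rational cocycles are dense. Choose one, $c'$, with $C\|c'-c\|\le1/4$, and let $m$ be a common denominator. By (\ref{comass}), the Cartier class $M=b_i(mc')$ satisfies $\alpha_i/2\le M/m\le2\alpha_i$ for large $i$.

In particular $M$ is big, with volume at most $(2m)^n$. So the last sentence of the theorem follows from Theorem \ref{inputs}. QED Theorem \ref{uniform}

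\medskip
{\bf Proof of Theorem \ref{main}:} Condition 3 implies condition 2 by Theorem \ref{uniform}.

Assume condition 2. Pull back to $X$ the divisor $M$ given by Theorem \ref{uniform} on $X_\alpha$. Let $M'$ be the movable part of the birational system $|kM|$. It is big, and $M'\le2mk\alpha$, so its volume is bounded. By Theorem \ref{inputs}, after applying an element of $\Bir(X)$ we may assume that $M'$ belongs to a fixed finite set. Then $\alpha\ge H$ for a fixed small ample class $H$. By Lemma \ref{dominate} we have $H^{n-1}\cdot\alpha\le1$. These two inequalities define a compact subset of the big cone. So condition 1 holds.

Assume condition 1. We may suppose that $\mathcal A$ itself lies in a compact set. We bound the diameter by the argument of Tosatti \cite{To}. Fix a coordinate ball in $X_\reg$. On it, the Ricci-flat currents of the classes $\alpha$ have bounded mass, and their volume form does not depend on $\alpha$. So the average length of a straight segment in the ball is bounded. Hence $X_\alpha$ contains a ball of bounded radius whose volume is bounded below. Volumes of balls grow at least linearly, so the diameter is bounded. This is condition 2.

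It remains to deduce condition 3 from the other two. The Seshadri constants are bounded below by Lemma \ref{dominate}. For loops we use Anderson's argument \cite{An2}. Suppose $B(x,r)$ contains an $\epsilon$-short loop, and put $s=r/\epsilon\le1$. Then some loop at $x$ of length at most $3r$ has infinite order in $H_1(B(x,s),\Z)$. In the maximal abelian cover of $B(x,s)$, a ball of radius $s/5$ therefore has volume at least $\lfloor1/(30\epsilon)\rfloor\vol B(x,s/10)$. Bishop--Gromov comparison holds on such local covers (see \cite{Wa}), so this volume is at most $Cs^{2n}$. The diameter bound gives $\vol B(x,s/10)\ge s^{2n}/C$. So $\epsilon$ is bounded below. QED Theorem \ref{main}

\medskip
{\bf Proof of Corollary \ref{criterion}:} Suppose the conjecture holds, and let nonzero integral classes $D_j$ span a fundamental domain. Up to $\Bir(X)$ we have $\alpha=\sum a_jD_j$ with $a_j\ge0$. The classes of volume 1 with all $a_j\le1$ form a compact subset of the big cone, so their diameters are bounded. Every other class dominates some $D_j$.

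Conversely, assume the stated property. Let $L$ be an extreme point of the convex hull of the big integral classes. There is no integral class $D\ne0$ with $L\ge2D\ge0$, since then $L+D$ and $L-D$ would both be big. Write $L=P+N$ for the divisorial Zariski decomposition. It follows that the coefficients of $N$ are less than 2.

Put $\alpha=P/\vol(L)^{1/n}$. If $X_\alpha$ has diameter greater than $d$, then $\alpha\ge D$ by hypothesis. Otherwise $\alpha\ge M/2m$ by Theorem \ref{uniform}, with $m$ bounded. In either case the previous paragraph bounds $\vol(L)$.

The movable part $M'$ of $|kL|$ is big, has bounded volume, and satisfies $M'\le kP$. As in the proof of Theorem \ref{main}, we may apply an element of $\Bir(X)$ so that $P$ lies in a fixed compact subset of the big cone. Since $\vol(P+N)=\vol(P)$, the components of $N$ lie in the augmented base locus of $P$ \cite{BFJ}. As $P$ ranges over the compact set, these loci lie in a fixed proper closed subset of $X$. So $N$ is bounded too, and $L$ belongs to a finite set. Part 3 of Theorem \ref{inputs} now gives the fundamental domain. QED Corollary \ref{criterion}

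\end{document}
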